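\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Systems with antisymmetric potentials]{Regularity for systems with antisymmetric potentials, without a Morrey condition on the solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $H^1$ solution of $-\dv(a\nabla u)=\Om\cdot\nabla u$ is H\"older continuous if the antisymmetric potential $\Om$ is small in the Morrey space $L^{2,m-2}$. No Morrey condition is imposed on $\nabla u$, the elliptic matrix $a$ need only be bounded and measurable, and the proof uses no gauge. For the Laplacian we determine all pairs $(p,q)$ for which smallness of $\Om$ in $L^{p,m-p}$ forces $W^{1,q}$ solutions to be regular.
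\end{abstract}

\maketitle

\section{Introduction}

Let $B=B_1(0)\subset\R^m$. In \cite{Riviere}, Rivi\`ere observed that harmonic maps, and the solutions of many related problems, satisfy a linear system
\begin{equation}\label{1.1}
-\Delta u=\Om\cdot\nabla u\quad\text{in }B,
\end{equation}
that is, $-\Delta u^i=\Om^{ij}\cdot\nabla u^j$ for $1\le i\le n$, with vector fields $\Om^{ij}=-\Om^{ji}$. He proved that for $m=2$ and $\Om\in L^2$ every solution $u\in H^1(B;\R^n)$ is continuous. For $m\ge3$ this is false \cite{Ri1}, and one turns to the Morrey norms
\[
\|f\|^p_{L^{p,\lambda}}=\sup_{x\in\R^m,\ r>0}r^{-\lambda}\int_{B_r(x)}|f|^p\,dx,
\]
where functions on $B$ are extended by zero. The norms $\|\Om\|_{L^{p,m-p}}$, $1\le p\le m$, are invariant under the scaling of \eqref{1.1}.

Rivi\`ere and Struwe \cite[Theorem 1.1]{RS} showed that $u$ is H\"older continuous when both $\Om$ and $\nabla u$ are small in $L^{2,m-2}$. Rupflin \cite{Rupflin}, Schikorra \cite{Schikorra} and Sharp \cite{Sharp} refined this theorem. In particular, Sharp obtains higher integrability of $\nabla u$, allows an inhomogeneous term, and requires smallness only of $\Om$. These results retain the hypothesis
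\begin{equation}\label{1.2}
\nabla u\in L^{2,m-2}.
\end{equation}
It places $u$ in $BMO$, so that $u$ can be paired with the div-curl term which appears in a Coulomb gauge. For $m=2$ condition \eqref{1.2} just says that $u\in H^1$. For $m\ge3$ it is an a priori regularity assumption on the solution.

The original proof in \cite{Riviere} instead uses a bounded matrix solution of the adjoint equation. For $m\ge3$ such solutions have been constructed under stronger assumptions on $\Om$, such as smallness in the Lorentz space $L^{(m,2)}$; see Guo and Xiang \cite{GX} and Bayer \cite{Bayer}. As explained in \cite{RS}, the necessary $L^\infty$ estimate of Wente type fails in Morrey spaces.

Our starting point is that boundedness is not needed. A function $\varphi\in H^1$ may be used to test \eqref{1.1} as soon as $\Om\varphi\in L^2$, and this weaker property follows directly from the antisymmetry. Indeed, ignoring data and boundary terms, let $\varphi$ solve the adjoint equation
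\[
\dv H=0,\qquad H=\nabla\varphi+\Om\varphi .
\]
Since $\Om^{ij}\varphi^i\varphi^j=0$, we have $\nabla|\varphi|^2=2\varphi^iH^i$, and therefore
\begin{equation}\label{1.3}
\Delta|\varphi|^2=2\nabla\varphi\cdot H .
\end{equation}
The right hand side is a div-curl product, with no change of gauge. Moreover, the solution $U$ of $-\Delta U=|\Om|^2$ satisfies $[U]_{BMO}\le C\|\Om\|^2_{L^{2,m-2}}$. Multiplying \eqref{1.3} by $U$ and applying \cite{CLMS}, we find
\[
\int|\Om|^2|\varphi|^2\,dx=-2\int U\,\nabla\varphi\cdot H\,dx
\le C\|\Om\|^2_{L^{2,m-2}}\int|\Om\varphi|^2\,dx,
\]
and the last term can be absorbed. Thus the potential of $|\Om|^2$ takes over the role that $u$ plays in \cite{RS}. A related use of antisymmetry, for potentials of order zero and with the maximum principle in place of the div-curl estimate, occurs in \cite{Ri2}.

Like the extension of Wente's inequality by Chanillo and Li \cite{CL}, this argument does not depend on the smoothness of the leading coefficients. Let $a$ be a measurable $m\times m$ matrix, not necessarily symmetric, with
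\begin{equation}\label{1.4}
a(x)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |a(x)\xi|\le\Lambda|\xi|\qquad\text{for all }\xi\in\R^m,
\end{equation}
and consider the system
\begin{equation}\label{1.5}
-\dv(a\nabla u)=\Om\cdot\nabla u\quad\text{in }B .
\end{equation}
Throughout, $\Om$ is antisymmetric. A solution is a map $u\in W^{1,1}$ with $|\Om||\nabla u|\in L^1$ which satisfies the equation in the sense of distributions. By the theorem of De Giorgi and Nash there is $\alpha_0=\alpha_0(m,\Lambda)\in(0,1]$ such that $H^1$ solutions of $\dv(a\nabla h)=0$ in $B_R$ satisfy
\begin{equation}\label{1.6}
\int_{B_r}|\nabla h|^2\,dx\le C\Big(\frac rR\Big)^{m-2+2\alpha_0}\int_{B_R}|\nabla h|^2\,dx,\qquad 0<r\le R .
\end{equation}

\begin{theorem}\label{th1}
Let $m\ge3$, $\Lambda\ge1$ and $0<\alpha<\alpha_0$. There exist $\ep>0$, $s>2$ and $C$, depending only on $m,\Lambda,\alpha$, with the following property. If $a$ satisfies \eqref{1.4} and $\|\Om\|_{L^{2,m-2}}\le\ep$, then every solution $u\in H^1(B;\R^n)$ of \eqref{1.5} belongs to $C^{0,\alpha}_{loc}\cap W^{1,s}_{loc}(B)$, and
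\[
[u]_{C^{0,\alpha}(B_{1/2})}+\|\nabla u\|_{L^s(B_{1/2})}\le C\|\nabla u\|_{L^2(B)} .
\]
\end{theorem}

To our knowledge this is new even for the Laplacian. H\"older continuity for $m=2$ follows by adding a dummy variable, so we also obtain a proof of the theorem of \cite{Riviere} without gauge theory.

Once \eqref{1.2} is removed, the hypotheses on $\Om$ and on $u$ can be varied independently, and one may ask for the exact range of exponents. Call a pair $(p,q)$ with $1\le p\le m$ and $1\le q<\infty$ \emph{admissible} if
\[
\frac1p+\frac1q<1,\qquad\text{or if}\qquad \frac1p+\frac1q=1\ \text{ and }\ p\le2 .
\]
We write $t'=t/(t-1)$ and $s_*=ms/(m+s)$.

\begin{theorem}\label{th2}
Let $m\ge3$, $1\le p\le m$ and $1\le q<\infty$.

{\rm(i)} Suppose that $(p,q)$ is admissible, and let $q<s<\infty$. There exists $\ep=\ep(m,p,q,s)>0$ such that, if $\|\Om\|_{L^{p,m-p}}\le\ep$ and $f\in L^{s_*}(B)$, every solution $u\in W^{1,q}(B;\R^n)$ of $-\Delta u=\Om\cdot\nabla u+f$ belongs to $W^{1,s}_{loc}(B)$. If $f=0$ and $u$ has compact support in $B$, then $u=0$.

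{\rm(ii)} Suppose that $(p,q)$ is not admissible. For every $\ep>0$ there are $\Om$ with $\|\Om\|_{L^{p,m-p}}\le\ep$ and a solution $u\in W^{1,q}(B;\R^{m+1})$ of \eqref{1.1} which does not belong to $W^{1,s}_{loc}(B)$ for any $s>\max\{q,m'\}$. If $q<m$, then $u$ is unbounded near the origin. If $q>m'$, there is also a nonzero solution in $W^{1,q}$ with compact support in $B$.
\end{theorem}

The case $1/p+1/q<1$ of part (i) is a perturbation result which does not need antisymmetry. The substance lies on the critical line, where $p=2$ is the exact threshold.

Part (ii) shows that Theorem~\ref{th1} is optimal in both exponents. Unbounded solutions appear if $H^1$ is replaced by $W^{1,q}$ for any $q<2$. They also appear if $\Om$ is only small in $L^{p,m-p}$ for some $p<2$, even with $\Om\in L^{2,m-2}$ and $u\in H^1$. At the corner $(p,q)=(m,m')$, finer positive and negative results in the Lorentz scale are due to Bayer \cite{Bayer}; they are not covered by part (i).

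\section{Harmonic maps for measurable metrics}

Let $N\subset\R^n$ be a closed submanifold of class $C^2$, and let $\pi(y)$ be the orthogonal projection onto $T_yN$. Let $g$ be a measurable Riemannian metric on $B$ such that $a=\sqrt{\det g}\;g^{-1}$ satisfies \eqref{1.4}. A map $u\in H^1(B;N)$ is weakly harmonic if
\begin{equation}\label{2.1}
\int_B a\nabla u\cdot\nabla\big(\pi(u)\phi\big)\,dx=0\qquad\text{for all }\phi\in C_0^\infty(B;\R^n).
\end{equation}
We say that $u$ is quasi-monotone if, for some $K\ge1$,
\begin{equation}\label{2.2}
r^{2-m}\int_{B_r(x)}|\nabla u|^2\,dx\le KR^{2-m}\int_{B_R(x)}|\nabla u|^2\,dx
\end{equation}
whenever $B_R(x)\subset B$ and $r\le R$.

For smooth metrics, partial regularity of stationary harmonic maps is due to Evans \cite{Evans} and Bethuel \cite{Bethuel}, and for $C^2$ targets to \cite{RS}. For $m\ge3$, Ishizuka and Wang \cite{IW} treated quasi-monotone maps when $g\in VMO$, and Li and Wang \cite{LW} studied piecewise Lipschitz metrics. Theorem~\ref{th1} removes the continuity assumptions on $g$.

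\begin{theorem}\label{th3}
Let $m\ge3$ and let $u\in H^1(B;N)$ be weakly harmonic. There exists $\ep_0=\ep_0(m,\Lambda,N)>0$ such that $u$ is locally H\"older continuous in every ball $B'\subset B$ with $\|1_{B'}\nabla u\|_{L^{2,m-2}}\le\ep_0$. If $u$ is quasi-monotone, then $u$ is locally H\"older continuous outside a relatively closed set of vanishing $(m-2)$-dimensional Hausdorff measure.
\end{theorem}

\begin{proof}
Write $\pi$ for $\pi(u)$. Since $\pi\nabla u=\nabla u$, equation \eqref{2.1} says that $\dv(a\nabla u)=\nabla\pi\cdot a\nabla u$. From $\pi^2=\pi$ we get $\pi(\nabla\pi)\pi=0$. Hence $u$ solves \eqref{1.5} with the antisymmetric potential
\[
\Om^{ij}=a^T\big(\pi\nabla\pi-(\nabla\pi)\pi\big)^{ij},\qquad |\Om|\le C|\nabla u| .
\]
The first assertion follows from Theorem~\ref{th1} after scaling.

For $\mathcal H^{m-2}$-almost every $x_0\in B$, the quantity $\delta(R)=R^{2-m}\int_{B_R(x_0)}|\nabla u|^2dx$ tends to zero with $R$; see \cite[Chapter IV]{Gia}. Applying \eqref{2.2} to the balls $B_{R/2}(x)$ with $x\in B'=B_{R/2}(x_0)$, we obtain $\|1_{B'}\nabla u\|^2_{L^{2,m-2}}\le CK\delta(R)$. So $u$ is H\"older continuous near every such $x_0$.
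\end{proof}

\section{Proof of Theorem~\ref{th1} and of Theorem~\ref{th2} (i)}

We use Euclidean norms for vectors and tensors; none of the constants will depend on $n$. Let $I_\beta=(-\Delta)^{-\beta/2}$ be the Riesz potential on $\R^m$. We need the Fefferman--Phong inequality \cite{Fef} in the following form \cite[Theorem 1]{SW}: for $0<\beta<m$ and $1<t<r\le m/\beta$,
\begin{equation}\label{3.1}
\|V I_\beta h\|_{L^t}\le C\|V\|_{L^{r,m-\beta r}}\|h\|_{L^t}.
\end{equation}
A smooth map $\phi$ tending to zero at infinity satisfies $|\phi|\le CI_1|\nabla\phi|$. For such maps we therefore have
\begin{equation}\label{3.2}
\|\Om\phi\|_{L^t}\le C\|\Om\|_{L^{p,m-p}}\|\nabla\phi\|_{L^t},\qquad 1<t<p .
\end{equation}
The restriction $t<p$ is the source of the difficulty on the critical line.

We treat two cases simultaneously.
\begin{itemize}
\item[(A)] The matrix $a$ satisfies \eqref{1.4}, $p=q=2$, and $2<s\le s_0$, where $s_0=s_0(m,\Lambda)>2$ will be fixed in Section 4.
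\item[(B)] The matrix $a$ is the identity, $(p,q)$ is admissible, and $q<s<\infty$.
\end{itemize}
In both cases $1<s'<q'\le p$ and $q'<m$. Set
\[
D\phi=a^T\nabla\phi+\Om\phi,\qquad\text{that is,}\quad (D\phi)^i=a^T\nabla\phi^i+\Om^{ij}\phi^j .
\]
By antisymmetry, the equation $-\dv(a\nabla u)=\Om\cdot\nabla u+f$ means that
\begin{equation}\label{3.3}
\int_B\nabla u\cdot D\phi\,dx=\int_Bf\cdot\phi\,dx\qquad\text{for all }\phi\in C_0^\infty(B;\R^n).
\end{equation}
The following lemma supplies the test functions.

\begin{lemma}\label{lm1}
In cases {\rm(A)} and {\rm(B)} there exist $\ep>0$ and $C$, depending only on $m,\Lambda,p,q,s$, such that the following holds if $\|\Om\|_{L^{p,m-p}}\le\ep$. For every $G\in C_0^\infty(B;\R^n\otimes\R^m)$ there is $\varphi$ with
\begin{equation}\label{3.4}
\varphi\in W^{1,q'}(B;\R^n),\qquad \Om\varphi\in L^{q'}(B),\qquad \dv(D\varphi-G)=0\ \text{ in }B,
\end{equation}
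and
\begin{equation}\label{3.5}
\|\varphi\|_{W^{1,s'}(B)}+\|\Om\varphi\|_{L^{s'}(B)}\le C\|G\|_{L^{s'}} .
\end{equation}
\end{lemma}

We postpone its proof to Section 4 and first deduce a reverse H\"older inequality.

\begin{lemma}\label{lm2}
Under the assumptions of Lemma~\ref{lm1}, let $u\in W^{1,q}(B;\R^n)$ satisfy \eqref{3.3}, with $f\in L^{s_*}(B)$. If $\nabla u\in L^{s_*}(B)$, then
\begin{equation}\label{3.6}
\|\nabla u\|_{L^s(B_{1/2})}\le C\big(\|\nabla u\|_{L^{s_*}(B)}+\|f\|_{L^{s_*}(B)}\big).
\end{equation}
If $f=0$ and $u$ has compact support in $B$, then $u=0$.
\end{lemma}

\begin{proof}
We claim that \eqref{3.3} holds for every compactly supported $\phi\in W^{1,q'}(B)$ with $\Om\phi\in L^{q'}$. If $\phi$ is bounded, this follows by mollification, since $|\Om||\nabla u|$ and $f$ are integrable. In general we use $\phi_k=\phi\min\{1,k/|\phi|\}$. These maps converge to $\phi$ in $W^{1,q'}$, and $\Om\phi_k\to\Om\phi$ in $L^{q'}$. Since $W^{1,s'}(B)$ embeds into the dual space of $L^{s_*}(B)$, we may pass to the limit on both sides.

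Given $G$, let $\varphi$ be as in Lemma~\ref{lm1}, and let $\tau\in C_0^\infty(B)$. We test \eqref{3.4} with $\tau u$ and \eqref{3.3} with $\tau\varphi$ to obtain
\begin{equation}\label{3.7}
\begin{split}
\int_B\nabla(\tau u)\cdot G\,dx&=\int_B\nabla(\tau u)\cdot D\varphi\,dx\\
&=\int_B\big(\tau f\cdot\varphi-\varphi^i\,a\nabla u^i\cdot\nabla\tau+u^i\,\nabla\tau\cdot(D\varphi)^i\big)\,dx .
\end{split}
\end{equation}
If $f=0$ and $u$ has compact support, we choose $\tau=1$ near this support. Then $\int\nabla u\cdot G\,dx=0$ for every $G$, and so $u=0$.

For \eqref{3.6} we choose $\tau=1$ on $B_{1/2}$ and subtract from $u$ its mean value, so that $\|u\|_{L^s}\le C\|\nabla u\|_{L^{s_*}}$. By \eqref{3.5} and Sobolev's embedding, the right hand side of \eqref{3.7} is at most
\[
C\big(\|\nabla u\|_{L^{s_*}}+\|f\|_{L^{s_*}}\big)\|G\|_{L^{s'}}
\]
in absolute value. As $G$ is arbitrary, \eqref{3.6} follows by duality.
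\end{proof}

The assumptions on $a$ and $\Om$ are preserved when a ball $B_R(x_0)\subset B$ is rescaled to $B$, with $\Om$ replaced by $R\,\Om(x_0+Rx)$. Thus Lemma~\ref{lm2} applies on every such ball.

\begin{proof}[Proof of Theorem~\ref{th2} {\rm(i)}]
Choose finitely many exponents $q=t_0<t_1<\dots<t_k=s$ with $(t_{j+1})_*\le t_j$. Let $\ep$ be so small that Lemma~\ref{lm2} holds with each of $t_1,\dots,t_k$ in place of $s$. Then $\nabla u\in L^{t_j}_{loc}$ implies $\nabla u\in L^{t_{j+1}}_{loc}$, and hence $\nabla u\in L^s_{loc}$. The last assertion is part of Lemma~\ref{lm2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $s=\min\{s_0,2m/(m-2)\}$. Then $s_*\le2$, and \eqref{3.6} gives
\begin{equation}\label{3.8}
\|\nabla u\|_{L^s(B_{1/2})}\le C\|\nabla u\|_{L^2(B)} .
\end{equation}
Write $u=h+v$ on $B_{1/2}$, where $\dv(a\nabla h)=0$ and $v\in H^1_0(B_{1/2})$. For $\phi\in C_0^\infty(B_{1/2};\R^n)$, from \eqref{3.8} and from \eqref{3.2} with $t=s'<2$ we obtain
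\[
\Big|\int a\nabla v\cdot\nabla\phi\,dx\Big|\le\|\nabla u\|_{L^s(B_{1/2})}\|\Om\phi\|_{L^{s'}}\le C\ep\|\nabla u\|_{L^2(B)}\|\nabla\phi\|_{L^2}.
\]
Hence $\|\nabla v\|_{L^2}\le C\ep\|\nabla u\|_{L^2(B)}$. Together with \eqref{1.6} this yields, for $0<\gamma\le1/2$ and $\ep\le1$,
\[
\int_{B_\gamma}|\nabla u|^2\,dx\le C_1\big(\gamma^{m-2+2\alpha_0}+\ep^2\big)\int_B|\nabla u|^2\,dx ,
\]
where $C_1=C_1(m,\Lambda)$. We fix first $\gamma$ and then $\ep$ so that the factor on the right is at most $\gamma^{m-2+2\alpha}$. By scaling and iteration,
\[
\int_{B_r(x_0)}|\nabla u|^2\,dx\le C\Big(\frac rR\Big)^{m-2+2\alpha}\int_{B_R(x_0)}|\nabla u|^2\,dx
\]
for all $B_R(x_0)\subset B$ and $r\le R$. Morrey's Dirichlet growth theorem \cite[Chapter III]{Gia} completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lm1}}

We work on $\R^m$, extending $a$ by the identity matrix and $\Om$ by zero. Let $\cP=\nabla\Delta^{-1}\dv$ be the orthogonal projection of $L^2$ onto the gradient fields. It is a Calder\'on--Zygmund operator, bounded on $L^t$ for $1<t<\infty$ uniformly in $n$. By interpolation its norm on $L^t$ tends to $1$ as $t\to2$.

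We recall Meyers' estimate \cite{Meyers}. If $\dv(a^T\nabla\varphi-F)=0$ with $\nabla\varphi,F\in L^2\cap L^t$, then
\[
\nabla\varphi=\cP\big((I-\Lambda^{-3}a^T)\nabla\varphi+\Lambda^{-3}F\big).
\]
The matrix $I-\Lambda^{-3}a^T$ has operator norm at most $(1-\Lambda^{-4})^{1/2}$. Hence there is $s_0=s_0(m,\Lambda)>2$ such that
\begin{equation}\label{4.1}
\|\nabla\varphi\|_{L^t}\le C\|F\|_{L^t}
\end{equation}
for $s_0'\le t\le2$. This fixes $s_0$. In case (B), estimate \eqref{4.1} holds for all $1<t<\infty$.

As in \cite{RS}, we first assume additional regularity and then approximate.

\begin{lemma}\label{lm3}
In cases {\rm(A)} and {\rm(B)} there exist $\ep>0$ and $C$, depending only on $m,\Lambda,p,q,s$, with the following property. Suppose that $a$ is smooth and equals the identity outside $B_2$, that $\Om\in C_0^\infty(B_2)$, and that $\|\Om\|_{L^{p,m-p}}\le\ep$. Then for every $G\in C_0^\infty(B)$ the equation $\dv(D\varphi-G)=0$ has a smooth solution on $\R^m$, tending to zero at infinity, with
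\begin{align}
\|\nabla\varphi\|_{L^{s'}}+\|\Om\varphi\|_{L^{s'}}&\le C\|G\|_{L^{s'}},\label{4.2}\\
\|\nabla\varphi\|_{L^{q'}}+\|\Om\varphi\|_{L^{q'}}&\le C_G .\label{4.3}
\end{align}
Here and below, $C_G$ depends only on $G$ and on $m,\Lambda,p,q,s,\ep$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lm1}]
Let $a_\delta$ and $\Om_\delta$, $0<\delta<1/2$, be standard mollifications of $a$ and $\Om$. Then $a_\delta$ satisfies \eqref{1.4}, $\Om_\delta$ is antisymmetric, and $\|\Om_\delta\|_{L^{p,m-p}}\le\|\Om\|_{L^{p,m-p}}$. Let $\varphi_\delta$ be given by Lemma~\ref{lm3}.

By \eqref{4.3} and Sobolev's inequality, along a sequence $\delta\to0$ the maps $\varphi_\delta$ converge to some $\varphi$ weakly in $W^{1,q'}(B)$ and almost everywhere in $B$. Also $a_\delta\to a$ and $\Om_\delta\to\Om$ almost everywhere. The products $\Om_\delta\varphi_\delta$ are bounded in $L^{q'}(B)$ and converge almost everywhere, hence weakly, to $\Om\varphi$. This gives \eqref{3.4}. Estimate \eqref{3.5} follows from \eqref{4.2}, Sobolev's inequality and lower semicontinuity.
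\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm3}]
\emph{Step 1: Existence.} Let $\dot H^1$ be the completion of $C_0^\infty(\R^m;\R^n)$ in the norm $\|\nabla\varphi\|_{L^2}$. Suppose that $\varphi\in\dot H^1$ solves
\[
\dv H=0,\qquad H=a^T\nabla\varphi+\Om\varphi-G .
\]
Then $\varphi$ is smooth, and outside $B_2$ it is harmonic with $\nabla\varphi=H$. The flux of $H$ through large spheres vanishes, so the expansion of $\varphi$ at infinity has no term of order $|x|^{2-m}$. Thus
\begin{equation}\label{4.4}
\varphi=O(|x|^{1-m}),\qquad |\nabla\varphi|+|H|=O(|x|^{-m}) .
\end{equation}
In particular $\nabla\varphi\in L^t$ for all $t>1$. For $t=s'$, estimates \eqref{4.1} and \eqref{3.2} give
\[
\|\nabla\varphi\|_{L^t}+\|\Om\varphi\|_{L^t}\le C\|G\|_{L^t}+C\ep\|\nabla\varphi\|_{L^t},
\]
which proves \eqref{4.2} for small $\ep$. Consequently $\varphi=0$ if $G=0$. Since $\varphi\mapsto\Om\varphi$ is compact from $\dot H^1$ to $L^2$, the Lax--Milgram lemma and the Fredholm alternative yield a solution for every $G$.

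If $q'<p$, the same estimate with $t=q'$ proves \eqref{4.3}. From now on we therefore assume that $q'=p\le2$.

\medskip
\emph{Step 2: The potential of $|\Om|^p$.} The fundamental solution $\Gamma$ of $-\dv(a\nabla\,\cdot\,)$ satisfies
\[
0\le\Gamma(x,y)\le C|x-y|^{2-m},\qquad
|\Gamma(x,y)-\Gamma(x_0,y)|\le C\frac{|x-x_0|^\sigma}{|y-x_0|^{m-2+\sigma}},
\]
the latter for $|y-x_0|\ge2|x-x_0|$. Here $C$ and $\sigma>0$ depend only on $m$ and $\Lambda$; see \cite{GW,HK}. In case (B) we take $\sigma=1$. In both cases, then, $\sigma>2-p$. Let
\[
U(x)=\int\Gamma(x,y)|\Om(y)|^p\,dy .
\]
This is a bounded $C^1$ solution of $-\dv(a\nabla U)=|\Om|^p$, with $U=O(|x|^{2-m})$ and $\nabla U=O(|x|^{1-m})$ at infinity.

Fix a ball $B_r(x_0)$ and write $U=U_1+U_2$, where $U_1$ is the contribution of $y\in B_{2r}(x_0)$. Then
\[
r^{-m}\int_{B_r(x_0)}U_1\,dx\le Cr^{2-m}\int_{B_{2r}(x_0)}|\Om|^p\,dy\le C\ep^pr^{2-p}.
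\]
Summing over dyadic annuli, for $x\in B_r(x_0)$ we also have
\[
|U_2(x)-U_2(x_0)|\le C\ep^pr^{2-p}\sum_{k\ge1}2^{k(2-p-\sigma)}\le C\ep^pr^{2-p}.
\]
Using Campanato's characterization of H\"older continuity when $p<2$, we conclude that
\begin{equation}\label{4.5}
[U]_{BMO}\le C\ep^2\ \text{ if }p=2,\qquad [U]_{C^{0,2-p}(\R^m)}\le C\ep^p\ \text{ if }p<2 .
\end{equation}
Moreover $\int_BU\,dx\le C\int|\Om|^p\,dy\le C\ep^p$. By \eqref{4.5} and the John--Nirenberg inequality it follows that $\|U\|_{L^s(B)}\le C$.

\medskip
\emph{Step 3: The basic identity.} Since $\Om^{ij}\varphi^i\varphi^j=0$, we have
\[
a^T\nabla|\varphi|^2=2\varphi^i(H^i+G^i).
\]
Set $X^2=\int|\Om|^p|\varphi|^2\,dx$, which is finite. Integrating by parts twice, as \eqref{4.4} permits, and using $\dv H=0$, we find
\[
X^2=\int\nabla U\cdot a^T\nabla|\varphi|^2\,dx=-2\int U\,\nabla\varphi\cdot H\,dx-2\int U\dv(\varphi^iG^i)\,dx .
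\]
The last integral is at most $C_G\|U\|_{L^s(B)}\|\varphi\|_{W^{1,s'}(B)}$ in absolute value. By \eqref{4.2} and Step 2, therefore,
\begin{equation}\label{4.6}
X^2\le2\Big|\int U\,\nabla\varphi\cdot H\,dx\Big|+C_G .
\end{equation}

\medskip
\emph{Step 4: The case $p=2$.} By \eqref{4.1} with $t=2$,
\[
\|\nabla\varphi\|_{L^2}+\|H\|_{L^2}\le C(X+\|G\|_{L^2}).
\]
The div-curl estimate \cite[Theorem II.1]{CLMS}, the duality of $\mathcal H^1$ and $BMO$, and \eqref{4.5} give
\[
\Big|\int U\,\nabla\varphi\cdot H\,dx\Big|\le C[U]_{BMO}\|\nabla\varphi\|_{L^2}\|H\|_{L^2}\le C\ep^2X^2+C_G .
\]
For small $\ep$ we obtain $X\le C_G$ from \eqref{4.6}, and \eqref{4.3} follows.

\medskip
\emph{Step 5: The case $p<2$.} Now $a$ is the identity, and we repeat Step 4 with a weight. With $M$ the Hardy--Littlewood maximal operator, let
\[
V=M\big(|\Om|+\ep1_B\big),\qquad \beta=1-\frac p2,\qquad w=V^{-2\beta}.
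\]
Then $V\ge|\Om|$ on $\R^m$ and $V\ge\ep$ on $B$. Since $M$ is bounded on $L^p$ and on $L^{p,m-p}$ \cite{CF}, we have
\[
\|V\|_{L^p}+\|V\|_{L^{p,m-p}}\le C\ep .
\]
As $0<2\beta<1$, the Coifman--Rochberg theorem shows that $w^{-1}$ is an $A_1$ weight, with constant depending only on $m$ and $p$. Hence $w\in A_2$, and $\cP$ is bounded on $L^2(w)$ with norm at most $C(m,p)$; see \cite[Chapter 7]{Duo}. Note that $\nabla\varphi=\cP(G-\Om\varphi)$ and $|\Om|^2w\le|\Om|^p$. Thus
\begin{equation}\label{4.7}
\|\nabla\varphi\|_{L^2(w)}+\|\Om\varphi\|_{L^2(w)}+\|H\|_{L^2(w)}\le CX+C_G .
\end{equation}

Because $\cP\nabla\varphi=\nabla\varphi$ and $\cP H=0$,
\[
\int U\,\nabla\varphi\cdot H\,dx=\int\big(U\cP\nabla\varphi-\cP(U\nabla\varphi)\big)\cdot H\,dx .
\]
By \eqref{4.5}, the kernel of this commutator is bounded by $C\ep^p|x-y|^{2\beta-m}$. Since $I_{2\beta}=I_\beta I_\beta$, it follows that
\[
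\Big|\int U\,\nabla\varphi\cdot H\,dx\Big|\le C\ep^p\,\big\|I_\beta|\nabla\varphi|\big\|_{L^2}\big\|I_\beta|H|\big\|_{L^2}.
\]
We apply \eqref{3.1} to $V^\beta$, with $t=2$ and $r=p/\beta$. This is allowed, as $p>1$ implies $r>2$, and we have $\|V^\beta\|_{L^{r,m-\beta r}}=\|V\|^\beta_{L^{p,m-p}}$. The dual form of the resulting inequality reads
\[
\|I_\beta F\|_{L^2}\le C\ep^\beta\|V^{-\beta}F\|_{L^2}=C\ep^\beta\|F\|_{L^2(w)} .
\]
Since $p+2\beta=2$, from \eqref{4.6} and \eqref{4.7} we again obtain $X^2\le C\ep^2X^2+C_G$. Thus $X\le C_G$ for small $\ep$. Finally, H\"older's inequality gives $\|F\|_{L^p}\le\|V\|^\beta_{L^p}\|F\|_{L^2(w)}$, so that \eqref{4.7} implies \eqref{4.3}.
\end{proof}

\section{Proof of Theorem~\ref{th2} (ii)}

Our solutions have the form $u=(g,v^1,\dots,v^m)$, with components numbered from $0$ to $m$. The function $g$ is the Newtonian potential of sources placed on disjoint spherical shells. On each shell, $v$ and $\Om$ are then chosen so as to produce the source. Auxiliary components proportional to $x/|x|$ also occur in the counterexample of Martino and Schikorra \cite{MS} for the $m$-Laplacian.

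Fix $\zeta\in C_0^\infty((1,2))$ with $\zeta\ge0$ and $\int_{\R^m}\zeta(|x|)^3\,dx=1$. The next lemma shows that a source of relative size $\theta^2$ can be produced by a potential of size $\theta$.

\begin{lemma}\label{lm4}
Let $S=\{r<|x-x_0|<2r\}$, $0<\theta\le1$ and $E,K>0$. Suppose that $g\in C^1(S)$ satisfies
\[
|\nabla g|\ge E,\qquad -\Delta g=\kappa\,\zeta(|x-x_0|/r)^3\quad\text{in }S,
\]
with a constant $\kappa$ such that $|\kappa|\le K\theta^2E/r$. Then there are a nonzero $v\in C_0^\infty(S;\R^m)$ and an antisymmetric $\Om$ such that $u=(g,v)$ solves \eqref{1.1} in $S$, and
\[
|\nabla v|+r|\Delta v|\le CE,\qquad |\Om|\le C\theta/r,\qquad C=C(m,K).
\]
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and $r=E=1$. Write $\zeta=\zeta(|x|)$ and set $v=\theta\zeta^3x/|x|$. Then
\[
|\nabla v|\le C\theta\zeta^2,\qquad|\Delta v|\le C\theta\zeta .
\]
Let $\Pi(x)$ be the orthogonal projection of $\R^m$ onto $\nabla g(x)^\perp$. As $m\ge3$, there is a unit vector $\xi$ orthogonal to both $x$ and $\nabla g(x)$. Hence
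\[
|\Pi\nabla v|\ge|\partial_\xi v|\ge\theta\zeta^3/2 .
\]
Where $\zeta=0$ we put $\omega^i=0$. Elsewhere, for $1\le i\le m$, we put
\[
\omega^i=\frac{\Delta v^i}{|\nabla g|^2}\nabla g+b\,\frac{\Pi\nabla v^i}{|\Pi\nabla v|^2},\qquad
b=\kappa\zeta^3-\sum_{j=1}^m\frac{\Delta v^j}{|\nabla g|^2}\nabla g\cdot\nabla v^j .
\]
Then $|b|\le C\theta^2\zeta^3$, and so $|\omega^i|\le C\theta$. By construction,
\[
\omega^i\cdot\nabla g=\Delta v^i,\qquad \sum_{i=1}^m\omega^i\cdot\nabla v^i=\kappa\zeta^3=-\Delta g .
\]
This is \eqref{1.1} with $\Om^{0i}=-\Om^{i0}=\omega^i$ and all other entries zero.
\end{proof}

Let $\cN f$ denote the Newtonian potential of $f$, so that $-\Delta\cN f=f$. If $f$ is radial about $x_0$, then
\begin{equation}\label{5.1}
|\nabla\cN f(x)|=c_m|x-x_0|^{1-m}\Big|\int_{B_{|x-x_0|}(x_0)}f\,dy\Big| .
\end{equation}
If in addition $f$ has integral zero and vanishes outside a ball centered at $x_0$, then $\cN f$ also vanishes outside this ball. This allows us to iterate the coated sphere construction of Hashin and Shtrikman \cite{HS}.

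\begin{lemma}\label{lm5}
Let $1<d<m$, $q=d'$ and $0<\theta\le1/2$. There is a nonzero solution $u\in W^{1,q}(\R^m;\R^{m+1})$ of $-\Delta u=\Om\cdot\nabla u$ on $\R^m$ such that $u$ and $\Om$ vanish outside $B$, and
\[
\|\Om\|^d_{L^{d,m-d}}\le C\theta^{d-2},\qquad \|\Om\|_{L^{p,m-p}}\le C\theta\quad\text{for }1\le p<d .
\]
The constants depend only on $m$, $d$ and $p$.
\end{lemma}

\begin{proof}
\emph{Step 1: The balls.} Let $\lambda=1-\theta^2$, and let $\ell=\ell(m,d)\in(0,1/4]$ be a number to be fixed in Step 3. The sets $A_+=B_{2^{-1/m}}$ and $A_-=B\setminus\overline{A_+}$ have equal volume. By Vitali's theorem, $B$ can be covered up to a null set by disjoint balls $B_{\rho_j}(z_j)$, $j\in\mathbb N$, each contained in $A_+$ or in $A_-$, with $\rho_j^{d/(m-d)}\le\ell$. Put $\ell_j=(\lambda\rho_j^m)^{1/(m-d)}$. Then
\[
\ell_j\le\ell\rho_j\le\ell,\qquad\sum_j\ell_j^{m-d}=\lambda .
\]

For finite words $J$ in the letters $j\in\mathbb N$, define $x_\emptyset=0$, $r_\emptyset=1$ and
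\[
x_{Jj}=x_J+r_Jz_j,\qquad R_{Jj}=r_J\rho_j,\qquad r_{Jj}=r_J\ell_j .
\]
For $J\ne\emptyset$, let $J^-$ be the word $J$ without its last letter, and set
\[
B_J=B_{R_J}(x_J),\qquad K_J=B_{r_J}(x_J),\qquad S_J=\{r_J<|x-x_J|<2r_J\}.
\]
We have $S_J\subset B_J\setminus K_J$, and the disjoint balls $B_{Jj}$ fill $K_J$ up to a null set. In particular, the shells $S_J$ are pairwise disjoint. Moreover, with $|J|$ the length of $J$,
\begin{equation}\label{5.2}
r_J^{m-d}=\lambda\,r_{J^-}^{-d}R_J^m,\qquad \sum_{|J|=k}r_J^{m-d}=\lambda^k .
\end{equation}
Let $\sigma_J=\pm1$ according as $B_J\subset A_\pm$.

\medskip
\emph{Step 2: The function $g$.} Put $g_\emptyset=\cN(1_{A_+}-1_{A_-})$. For $J\neq\emptyset$ define
\[
f_J=\frac{\theta^2|B|}{\lambda}\,r_J^{-d}\,\zeta\Big(\frac{|x-x_J|}{r_J}\Big)^3,\qquad
g_J=\sigma_J\,\cN\big(r_J^{-d}1_{K_J}+f_J-r_{J^-}^{-d}1_{B_J}\big).
\]
By \eqref{5.2}, the three terms in brackets have integrals $|B|r_J^{m-d}$ times $1$, $\theta^2/\lambda$ and $-1/\lambda$. These numbers sum to zero, so the $C^1$ function $g_J$ vanishes outside $B_J$. Likewise, $g_\emptyset$ vanishes outside $B$.

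From \eqref{5.1}, for all $J$ we have
\begin{equation}\label{5.3}
|\nabla g_J(x)|\le C\,r_J^{m-d}\big(r_J+|x-x_J|\big)^{1-m},
\end{equation}
with $C=C(m)$. Since $(m-1)q>m$ and $(d-1)q=d$, it follows that $\int|\nabla g_J|^q\,dx\le Cr_J^{m-d}$. For fixed $k$, the balls $B_J$ with $|J|=k$ are disjoint, and so
\[
\Big\|\sum_{|J|=k}\nabla g_J\Big\|_{L^q}^q\le C\lambda^k .
\]
Thus $g=\sum_Jg_J$ converges in $W_0^{1,q}(B)$. The sources telescope:
\[
-\Delta\sum_{|J|\le k}g_J=\sum_{1\le|J|\le k}\sigma_Jf_J+\sum_{|J|=k}\sigma_Jr_J^{-d}1_{K_J}.
\]
The last sum has $L^1$ norm $|B|\lambda^k$, which tends to zero. Therefore
\begin{equation}\label{5.4}
-\Delta g=\sum_{J\ne\emptyset}\sigma_Jf_J\in L^1(\R^m).
\end{equation}

\medskip
\emph{Step 3: The solution.} On $S_J$ the function $g$ is the sum of $g_J$ and of the functions $g_I$, where $I$ runs through the proper initial segments of $J$. We have $2r_J\le R_J/2$ and $1-2^{-m}/\lambda\ge1/2$. Hence \eqref{5.1} gives
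\[
|\nabla g_J|\ge2c\,r_J^{1-d}\quad\text{on }S_J,
\]
with $c=c(m)>0$. If $|I|=|J|-i$, then $r_J\le\ell^ir_I$, and \eqref{5.3} gives
\[
|\nabla g_I|\le Cr_I^{1-d}\le C\ell^{i(d-1)}r_J^{1-d}.
\]
We fix $\ell$ so that $C\sum_{i\ge1}\ell^{i(d-1)}\le c$. Then $|\nabla g|\ge c\,r_J^{1-d}$ on $S_J$.

Lemma~\ref{lm4} now applies on $S_J$ with $E=c\,r_J^{1-d}$ and $K=K(m)$. It yields $v_J\in C_0^\infty(S_J;\R^m)$ and a potential $\Om$ on $S_J$ with
\begin{equation}\label{5.5}
|\Om|\le C\theta/r_J,\qquad \int\big(|\nabla v_J|^q+|\Delta v_J|\big)\,dx\le Cr_J^{m-d}.
\end{equation}
Set $\Om=0$ outside the shells. By \eqref{5.2}, the series $v=\sum_Jv_J$ converges in $W^{1,q}_0(B)$, and $\Delta v=\sum_J\Delta v_J\in L^1(\R^m)$. In view of \eqref{5.4}, the nonzero map $u=(g,v)$ solves the system on $\R^m$.

\medskip
\emph{Step 4: The Morrey norms.} Let $1\le p\le d$, and put
\[
\Theta=\frac{\theta^p}{1-\lambda\ell^{d-p}} .
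\]
Since $\sum_j\ell_j^{m-p}\le\lambda\ell^{d-p}$, summing \eqref{5.5} over all words which begin with $J$ gives
\begin{equation}\label{5.6}
\int_{B_J}|\Om|^p\,dx\le C\Theta\,r_J^{m-p}.
\end{equation}
In the same way, $\int_{\R^m}|\Om|^p\,dx\le C\Theta$. This takes care of balls $B_t(y)$ with $t\ge1$.

Let $t<1$. On the shells $S_I$ with $r_I>t$ we have $|\Om|\le C\theta/t$. These shells contribute at most $C\theta^pt^{m-p}$ to the integral of $|\Om|^p$ over $B_t(y)$. Every other shell lies in one of the disjoint balls $B_J$ with $r_J\le t<r_{J^-}$. For these words, \eqref{5.2} gives
\[
r_J^{m-p}\le t^{d-p}r_J^{m-d}\le t^{-p}\min\{t,R_J\}^m .
\]
If $B_J$ meets $B_t(y)$, then $B_J\cap B_{3t}(y)$ contains a ball of radius $\min\{t,R_J\}$. The sum of $r_J^{m-p}$ over the balls which meet $B_t(y)$ is therefore at most $3^mt^{m-p}$. By \eqref{5.6} we conclude that
\[
\|\Om\|^p_{L^{p,m-p}}\le C\Theta .
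\]
It remains to note that $\Theta=\theta^{d-2}$ if $p=d$, while $\Theta\le C\theta^p$ if $p<d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2} {\rm(ii)}]
\emph{The case $q>m'$.} Let $d=q'\in(1,m)$. Since $(p,q)$ is not admissible, either $p<d$ or $p=d>2$. In both cases Lemma~\ref{lm5} provides $u_0$ and $\Om_0$ with $\|\Om_0\|_{L^{p,m-p}}$ as small as we wish. Let $t_k=4^{-k}$ and $y_k=2t_ke_1$ for $k\ge1$. The balls $B_{t_k}(y_k)$ are disjoint and lie in $B_{3/4}$. Set
\[
u(x)=\sum_{k\ge1}k^{-2}t_k^{1-m/q}\,u_0\Big(\frac{x-y_k}{t_k}\Big),\qquad
\Om(x)=\sum_{k\ge1}t_k^{-1}\Om_0\Big(\frac{x-y_k}{t_k}\Big).
\]
The first series converges in $W^{1,q}_0(B)$.

A ball of radius $t$ meets at most $3^m$ of the balls $B_{t_k}(y_k)$ with $t_k>t$, and $\sum_{t_k\le t}t_k^{m-p}\le Ct^{m-p}$. Hence $\|\Om\|_{L^{p,m-p}}\le C\|\Om_0\|_{L^{p,m-p}}$. For the same reason $\Om\in L^{d,m-d}$. In particular $|\Om||\nabla u|\in L^1$, and $u$ is a nonzero solution of \eqref{1.1} with compact support in $B$.

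By H\"older's inequality, for $s>q$ we have
\[
\|\nabla u\|_{L^s(B_{t_k}(y_k))}\ge c\,k^{-2}t_k^{m/s-m/q}\to\infty .
\]
If $q<m$, then $k^{-2}t_k^{1-m/q}\to\infty$ as well, and $u$ is unbounded near the origin.

\medskip
\emph{The case $q\le m'$.} Since $\|\Om\|_{L^{p,m-p}}\le C\|\Om\|_{L^m}$, it suffices to treat $(p,q)=(m,m')$. For $0<\theta\le1/2$ and $k\ge1$ let
\[
r_k=2^{-k},\qquad\theta_k=\theta k^{-2/5},\qquad F_0=1,\qquad F_k=(1-\theta_k^2)F_{k-1}.
\]
Then
\begin{equation}\label{5.7}
\exp(-Ck^{1/5})\le F_k\le\exp(-\theta^2k^{1/5}).
\end{equation}
Define
\[
g=\cN\Big(\sum_{k\ge1}\theta_k^2F_{k-1}\,r_k^{-m}\zeta(|x|/r_k)^3\Big).
\]
The source has mass $F_k$ in $B_{r_k}$. By \eqref{5.1}, $|\nabla g|$ is therefore comparable to $F_kr_k^{1-m}$ on $S_k=\{r_k<|x|<2r_k\}$. Lemma~\ref{lm4}, applied on $S_k$ with $\theta_k$ in place of $\theta$, yields $v_k$ and $\Om$. As $m\ge3$, we have
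\[
\int_B|\Om|^m\,dx\le C\sum_k\theta_k^m\le C\theta^m .
\]
Moreover, by \eqref{5.7},
\[
\sum_k\int_{S_k}\big(|\nabla g|^{m'}+|\nabla v_k|^{m'}+|\Delta v_k|\big)\,dx\le C\sum_kF_k<\infty .
\]
Thus $u=(g,\sum_kv_k)\in W^{1,m'}(B;\R^{m+1})$ solves \eqref{1.1}.

By the lower bound in \eqref{5.7}, the oscillation of $g$ on $S_k$ is at least $cF_kr_k^{2-m}$, which tends to infinity. Likewise, for $s>m'$,
\[
\int_{S_k}|\nabla g|^s\,dx\ge c\,F_k^s\,r_k^{m-s(m-1)}\to\infty .
\]
Choosing $\theta$ small completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bayer} C.~Bayer, \emph{Regularity and Rivi\`ere's $GL(m)$-gauge construction for elliptic systems with antisymmetric potentials in arbitrary dimensions}, arXiv:2609.00826.

\bibitem{Bethuel} F.~Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. 78 (1993), 417--443.

\bibitem{CL} S.~Chanillo and Y.~Y.~Li, \emph{Continuity of solutions of uniformly elliptic equations in $\R^2$}, Manuscripta Math. 77 (1992), 415--433.

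\bibitem{CF} F.~Chiarenza and M.~Frasca, \emph{Morrey spaces and Hardy--Littlewood maximal function}, Rend. Mat. Appl. (7) 7 (1987), 273--279.

\bibitem{CLMS} R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993), 247--286.

\bibitem{Duo} J.~Duoandikoetxea, \emph{Fourier analysis}, Graduate Studies in Mathematics 29, Amer. Math. Soc., 2001.

\bibitem{Evans} L.~C.~Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. 116 (1991), 101--113.

\bibitem{Fef} C.~Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983), 129--206.

\bibitem{Gia} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GW} M.~Gr\"uter and K.-O.~Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982), 303--342.

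\bibitem{GX} C.-Y.~Guo and C.-L.~Xiang, \emph{Conservation law of harmonic mappings in supercritical dimensions}, C. R. Math. Acad. Sci. Paris 362 (2024), 769--773.

\bibitem{HS} Z.~Hashin and S.~Shtrikman, \emph{A variational approach to the theory of the effective magnetic permeability of multiphase materials}, J. Appl. Phys. 33 (1962), 3125--3131.

\bibitem{HK} S.~Hofmann and S.~Kim, \emph{The Green function estimates for strongly elliptic systems of second order}, Manuscripta Math. 124 (2007), 139--172.

\bibitem{IW} W.~Ishizuka and C.~Y.~Wang, \emph{Harmonic maps from manifolds of $L^\infty$-Riemannian metrics}, Calc. Var. Partial Differential Equations 32 (2008), 387--405.

\bibitem{LW} H.~Li and C.~Y.~Wang, \emph{Harmonic maps on domains with piecewise Lipschitz continuous metrics}, arXiv:1108.4298.

\bibitem{MS} D.~Martino and A.~Schikorra, \emph{Non-regularizing properties of $n$-Laplace systems with antisymmetric potentials in critical Lebesgue spaces}, arXiv:2608.23105.

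\bibitem{Meyers} N.~G.~Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{Ri1} T.~Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995), 197--226.

\bibitem{Riviere} T.~Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007), 1--22.

\bibitem{Ri2} T.~Rivi\`ere, \emph{Sub-criticality of Schr\"odinger systems with antisymmetric potentials}, J. Math. Pures Appl. 95 (2011), 260--276.

\bibitem{RS} T.~Rivi\`ere and M.~Struwe, \emph{Partial regularity for harmonic maps and related problems}, Comm. Pure Appl. Math. 61 (2008), 451--463.

\bibitem{Rupflin} M.~Rupflin, \emph{An improved uniqueness result for the harmonic map flow in two dimensions}, Calc. Var. Partial Differential Equations 33 (2008), 329--341.

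\bibitem{SW} E.~Sawyer and R.~L.~Wheeden, \emph{Weighted inequalities for fractional integrals on Euclidean and homogeneous spaces}, Amer. J. Math. 114 (1992), 813--874.

\bibitem{Schikorra} A.~Schikorra, \emph{A remark on gauge transformations and the moving frame method}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 503--515.

\bibitem{Sharp} B.~Sharp, \emph{Higher integrability for solutions to a system of critical elliptic PDE}, Methods Appl. Anal. 21 (2014), 221--240.

\end{thebibliography}

\end{document}
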